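\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\del}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[Large data modified scattering with a repulsive potential]
{Large data modified scattering for the defocusing cubic Schr\"odinger equation with a repulsive potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on the line,
\[ i\del_tu+\tfrac12\del_x^2u-Vu=|u|^2u, \]
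where $V$ is a repulsive Dirac delta or, more generally, a compactly supported repulsive potential. We prove that every solution with data in a weighted Sobolev space decays like $|t|^{-1/2}$ and is asymptotic to a free wave with a logarithmic phase correction. We assume no smallness and no symmetry, either of the data or of the potential. The corresponding result was known for small data (see \cite{MMS,GPR,CP}), and for large data when the equation is integrable or a small perturbation of an integrable one (Deift--Zhou \cite{DZ03,DZ02}). Our proof uses the Lax pair outside the support of $V$ to estimate the waves which move toward the potential. This gives a strong local decay estimate, and hence the convergence of the scattering data of the solution.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

This paper concerns the Cauchy problem
\begin{equation}\label{NLS}\tag{NLS$_V$}
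\begin{cases}
i\del_tu+\frac12\del_x^2u-Vu=|u|^2u, & (t,x)\in\R\times\R,\\
u(0,x)=u_0(x).
\end{cases}
\end{equation}
We make the following assumption throughout.
\begin{itemize}
\item[(V)] $V=-\gamma\delta_0+V_0$ and $V\ne0$. Here $\gamma\le0$, and $V_0$ is bounded, compactly supported, nondecreasing on $(-\infty,0]$ and nonincreasing on $[0,\infty)$.
\end{itemize}
Thus $V$ is a positive measure. The basic example is the repulsive delta potential, $V_0=0$. The operator $H=-\frac12\del_x^2+V$ is self-adjoint on
\[ \cD(H)=\{\phi\in H^1(\R)\cap H^2(\R\setminus\{0\}):\phi'(0+)-\phi'(0-)=-2\gamma\phi(0)\}, \]
which is $H^2(\R)$ if $\gamma=0$. We take the data in
\[ \Sigma_H:=\{\phi\in\cD(H):\jb{x}^2\phi\in H^1(\R)\},\qquad \jb{x}:=(1+|x|^2)^{1/2}. \]
The Cauchy theory is standard.

\begin{proposition}[see \cite{C,AN}]\label{prop:GWP}
For $u_0\in\Sigma_H$, \eqref{NLS} has a unique solution $u\in C(\R;\cD(H))\cap C^1(\R;L^2)$. The mass $\|u\|_{L^2}^2$ and the energy
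\[ E(u)=\frac12\|\del_xu\|_{L^2}^2+\int|u|^2dV+\frac12\|u\|_{L^4}^4 \]
are conserved, so that $u$ is bounded in $H^1$. Moreover, $\|\jb{x}^2u(t)\|_{L^2}$ is locally bounded in $t$.
\end{proposition}

The last assertion follows by differentiating $\|w^2u\|_{L^2}^2$ for $w=\min\{\jb{x},L\}$ and using $\|w\del_xu\|_{L^2}^2\lesssim\|u\|_{\cD(H)}\|w^2u\|_{L^2}$.

For a nonlinearity $\pm|u|^{p-1}u$ with $p>5$, the behavior of large solutions has been studied by concentration compactness. Banica--Visciglia \cite{BV} proved scattering for the defocusing equation with a repulsive delta potential, and Lafontaine \cite{L} treated regular repulsive potentials. Ikeda--Inui \cite{II} classified the solutions of the focusing equation with a repulsive delta potential below the standing waves.

The cubic nonlinearity is the one which arises in the physical models, and these methods do not reach it. It is of long range: the solutions are not asymptotically linear, and the phase needs a logarithmic correction. For $V=0$ and small solutions, this \emph{modified scattering} was established by Ozawa \cite{O} and Hayashi--Naumkin \cite{HN}. It was extended to regular potentials by Naumkin \cite{N}, Delort \cite{D}, Germain--Pusateri--Rousset \cite{GPR} and Chen--Pusateri \cite{CP}, and to the repulsive delta potential by Masaki--Murphy--Segata \cite{MMS}. All of these results require small data.

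Large data have been treated by inverse scattering. Deift--Zhou \cite{DZ03} obtained the asymptotics for $V=0$ whenever $u_0\in H^1$ and $xu_0\in L^2$. Some decay of the data is necessary for this, see Chen \cite{Ch}. In \cite{DZ02}, Deift--Zhou allowed a higher order term with a small coefficient. The delta potential preserves integrability for even solutions, which was used by Deift--Park \cite{DP} in the focusing case. For large solutions with a repulsive delta potential and no symmetry, local decay without a rate follows from virial estimates, see Cuccagna--Maeda \cite{CM}. To our knowledge, neither the sharp decay rate nor modified scattering has been proved for general large data for any potential satisfying (V).

\subsection{Main Results}

Our main result removes the smallness assumption.

\begin{theorem}[modified scattering]\label{thm:main}
Assume {\rm(V)} and let $u_0\in\Sigma_H$. Then the solution of \eqref{NLS} satisfies
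\[ \|u(t)\|_{L^\infty}\le C\jb{t}^{-1/2},\qquad t\in\R. \]
Moreover, there is a bounded continuous function $W$ with $\|W\|_{L^2}=\|u_0\|_{L^2}$ and $W(0)=0$ such that
\begin{equation}\label{asym}
u(t,x)=\frac1{\sqrt t}\,W\Big(\frac xt\Big)\exp\Big(\frac{ix^2}{2t}-i\Big|W\Big(\frac xt\Big)\Big|^2\log t\Big)+R(t,x),
\end{equation}
where $\|R(t)\|_{L^\infty}=O(t^{-1/2-\kappa})$ and $\|R(t)\|_{L^2}\to0$ as $t\to\infty$. Here $\kappa>0$ is an absolute constant.
\end{theorem}

The behavior as $t\to-\infty$ is obtained by applying the theorem to $\overline{u(-t)}$. The main step of the proof is the following estimate.

\begin{theorem}[local decay]\label{thm:local}
Assume {\rm(V)} and let $u_0\in\Sigma_H$. For every $\sigma<1$ and $L>0$,
\[ \sup_{|x|\le L}\int_\R\jb{t}^{2\sigma}|u(t,x)|^2dt<\infty. \]
\end{theorem}

\begin{remark}
By \eqref{asym}, the rate $t^{-1/2}$ is optimal for every nonzero solution. The range $\sigma<1$ corresponds to the local decay $t^{-3/2}$ of the linear flow. On the other hand, our value of $\kappa$ is small, and our class of data is smaller than the space $\{u_0\in H^1:xu_0\in L^2\}$ used for small data. We do not treat attractive potentials or the focusing sign.
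\end{remark}

\subsection{Difficulties and Ideas of the proofs}

The small data theory needs $\|(x+it\del_x)u\|_{L^2}$, or its analogue for $H$, to grow more slowly than $t^{1/4}$. For large data, the pseudo-conformal law gives only $t^{1/2}$. We work instead with the scattering data of $u(t)$ for the Zakharov--Shabat system. They are not conserved, but they are changed only by the values of $u$ on the support of $V$. So we need these values to be integrable in time, with room to spare. The Morawetz estimate gives only square integrability.

To improve it, we cut the line at the two ends of the potential. On each outer half-line, $u$ solves the integrable equation exactly, and we attach to it a Weyl function $n(t,s)$. This is a nonlinear Laplace transform, defined for $\re s\ge0$. The outgoing waves are large, and $n$ is large at their frequencies. The incoming waves correspond to the quadrant $\im s\le0$. The key point is that a local conservation law becomes dissipative in this quadrant, and forces $n$ to decay there like a power of $t$, whatever the size of the data.

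The quadrant is mapped by $\omega=s^2/2$ onto a half-plane, whose boundary carries all the time frequencies. Hence the Riccati equation for $n$, restricted to the boundary of the quadrant, gives a complete boundary condition for $u$ near the potential. The outgoing waves do not appear in it, and its nonlinear terms are small for large times. A bootstrap argument then yields Theorem \ref{thm:local}.

Several tools come from earlier work. The substitution in the Morawetz estimate is as in \cite{KMM,CM}. Conservation laws with a spectral parameter were used for local smoothing by Harrop-Griffiths--Killip--Visan \cite{HKV}. The relation between boundary values and spectral functions in a quadrant is the global relation of Fokas, see \cite{FIS}, and the use of a Riccati equation on the Fourier side resembles Simon's approach to inverse spectral theory \cite{Si}. The final step is the $\bar\del$ steepest descent method of \cite{DMM}, with the mollified extensions of Cuccagna--Pelinovsky \cite{CPe}.

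\subsection{Organization of the paper}

Section 2 collects the decay which follows from virial identities. In Section 3, we estimate the incoming waves. Theorem \ref{thm:local} is proved in Section 4, and Theorem \ref{thm:main} in Section 5. Appendix A contains the steepest descent argument.

By the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$, we assume from now on that $V$ is supported in $(-\frac12,\frac12)$ and that $L=1$. We consider only $t\ge0$, and write $\rho:=|u|^2$. Implicit constants may depend on $u_0$, $V$ and $\sigma$, but not on time or on the spectral parameter.

\section{Virial Estimates}

Let $\phi(0)=0$ and let $\phi'$ be bounded and Lipschitz. We set $I_\phi:=\int\phi\im(\bar uu_x)dx$. The virial identity reads
\begin{equation}\label{virial}
I_\phi'=\int\phi'\Big(|u_x|^2+\frac12\rho^2\Big)dx+\frac14\int\phi''\rho_x\,dx+\int\rho\,dm_\phi,
\end{equation}
where $m_\phi:=-\gamma\phi'(0)\delta_0-\phi\,\del_xV_0$. If $x\phi\ge0$, then $m_\phi$ is a nonnegative measure of total mass $\int\phi'dV$. We also set
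\[ \ell(t)^2:=\int e^{-|x|}(|u|^2+|u_x|^2)dx,\quad z^\pm(t):=u(t,\pm1),\quad N^\pm(t):=\pm u_x(t,\pm1). \]

\begin{lemma}\label{lem:Mor}
The functions $\ell$, $z^\pm$ and $N^\pm$ belong to $L^2(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\lambda=\frac14\min\{1,V(\R)\}$, $\phi'=e^{-\lambda|x|}$ and $v=e^{-\lambda|x|/2}u$. An integration by parts on each half-line gives
\[ \int\phi'|u_x|^2+\frac14\int\phi''\rho_x=\|v_x\|_{L^2}^2-\frac\lambda2|v(0)|^2. \]
The mass of $m_\phi$ is at least $2\lambda$, and $\rho\ge\frac12|v(0)|^2-\|v_x\|_{L^2}^2$ on $[-1,1]$. Therefore
\begin{equation}\label{Mor}
I_\phi'\ge\frac12\|v_x\|_{L^2}^2+\frac\lambda2|v(0)|^2\gtrsim\ell^2.
\end{equation}
Since $I_\phi$ is bounded, $\ell\in L^2$. Also $|z^\pm|\lesssim\ell$.

Next, let $g(t,y)=u(t,1+y)-u(t,1-y)$ for $0\le y\le\frac12$. Then $g(t,0)=0$, and $ig_t+\frac12g_{yy}$ is $O(\ell)$ in $H^1(0,\frac12)$. For a cutoff $\chi$ equal to $1$ near $0$ and to $0$ near $\frac12$, we get
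\[ \frac d{dt}\int_0^{1/2}\chi\im(\bar gg_y)dy=\frac12|g_y(t,0)|^2+O(\ell^2). \]
As $g_y(t,0)=2N^+$, this shows $N^+\in L^2$. The proof for $N^-$ is the same.
\end{proof}

\begin{lemma}\label{lem:pc}
For $t\ge0$ and $T\ge1$, we have
\begin{gather}
|u(t,x)|\lesssim\jb{t}^{-1/2}\jb{x}^{1/2},\qquad \|u(t)\|_{H^1(-1,1)}\lesssim\jb{t}^{-1/2},\label{point}\\
\int_T^{2T}\ell^2dt\lesssim T^{-3/5}.\label{rate}
\end{gather}
\end{lemma}

\begin{proof}
Let
\[ \mathcal E:=\|(x+it\del_x)u\|_{L^2}^2+t^2\Big(2\int\rho\,dV+\int\rho^2\Big)=\int x^2\rho-2tI_x+2t^2E. \]
By \eqref{virial} with $\phi=x$, we have $\mathcal E'\le t\int\rho^2+4t\int\rho\,dV$. Hence $(\mathcal E/t)'\lesssim\ell^2$, and Lemma \ref{lem:Mor} gives, for $t\ge1$,
\begin{equation}\label{pc}
\Big\|u_x-\frac{ix}tu\Big\|_{L^2}^2+\int\rho\,dV+\int\rho^2\lesssim\frac1t.
\end{equation}
In particular $\|\del_x|u|\|_{L^2}\lesssim t^{-1/2}$, and $|u|\lesssim t^{-1/2}$ at some point of the support of $V$. This and \eqref{pc} prove \eqref{point}.

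Let $\phi$ be as in \eqref{Mor}, let $\Lambda=T^{3/5}$, and let $\tilde\phi=\phi\,\chi(x/\Lambda)$, where $\chi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. For $t\in[T,2T]$, \eqref{pc} gives
\[ \int_{|x|\le2\Lambda}\rho\lesssim T^{-1/5},\qquad \int_{|x|\le2\Lambda}\big(|u_x|^2+\rho^2+\Lambda^{-2}\rho\big)\lesssim T^{-1}. \]
Thus $|I_{\tilde\phi}|\lesssim T^{-3/5}$ and $|I_{\tilde\phi}'-I_\phi'|\lesssim(\Lambda T)^{-1}+e^{-\lambda\Lambda}$. Integrating \eqref{Mor} over $[T,2T]$, we obtain \eqref{rate}.
\end{proof}

\section{Estimates for the Incoming Waves}

\subsection{Jost Solutions}

We use the Lax pair
\[ \cX=\begin{pmatrix}0&-\bar u\\-u&s\end{pmatrix},\qquad
\cT=\frac12\begin{pmatrix}-\rho&s\bar u-\bar u_x\\ su+u_x&\rho-s^2\end{pmatrix}. \]
A direct calculation using \eqref{NLS} shows that
\begin{equation}\label{curv}
i\cX_t-\cT_x+[\cX,\cT]=\begin{pmatrix}0&\bar u\\-u&0\end{pmatrix}V.
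\end{equation}
For $\re s\ge0$, the Jost solution $\psi=(a,b)^{T}$ of $\psi_x=\cX\psi$ is defined by
\begin{equation}\label{Volt}
a(x)=1+\int_x^\infty\bar ub\,dy,\qquad b(x)=\int_x^\infty e^{-s(y-x)}ua\,dy.
\end{equation}
Since $\jb{x}u(t)\in L^1$, the Volterra series converges. The solution is analytic in $\re s>0$, and $\psi$ and $\del_s\psi$ are continuous and bounded for $\re s\ge0$ and $x\ge-1$, locally uniformly in $t$. See \cite{FT} for these standard facts.

We also have
\begin{equation}\label{Laxt}
i\psi_t=\cT\psi\qquad\text{for }x\ge1.
\end{equation}
Indeed, if $\re s>0$, then $\psi$ depends smoothly on $u\in L^2$. By \eqref{curv}, $i\psi_t-\cT\psi$ solves the same equation in $x$ as $\psi$, and it tends to $0$ as $x\to\infty$. Hence it vanishes. The case $\re s=0$ follows by continuity.

The equation for $\psi$ gives
\begin{equation}\label{herm}
|a|^2-|b|^2=1+2\re s\int_x^\infty|b|^2dy.
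\end{equation}
So the Weyl function $n:=b/a$ satisfies $|n|<1$ and
\begin{equation}\label{Ricx}
n_x=sn-u+\bar un^2.
\end{equation}
It follows that
\begin{equation}\label{theta}
\vartheta:=\tanh^{-1}|n|\qquad\text{satisfies}\qquad\vartheta_x\ge-|u|.
\end{equation}

We denote by $n^+(t,s)$ the value of $n$ at $x=1$, and by $n^-(t,s)$ the same quantity for the reflected solution $u(t,-x)$. By \eqref{Laxt},
\begin{equation}\label{Rict}
i\del_tn^\pm=-\frac{s^2}2n^\pm+\frac12(N^\pm+sz^\pm)+G^\pm,
\end{equation}
where
\begin{equation}\label{G}
G^\pm:=|z^\pm|^2n^\pm+\frac12\big(\overline{N^\pm}-s\overline{z^\pm}\big)(n^\pm)^2.
\end{equation}
The estimates below hold for both signs, and we drop the sign when no confusion can arise. We set
\[ \Omega:=\{s:\re s\ge0,\ \im s\le0\},\qquad s_0:=4+4\sup_t\|u(t)\|_{L^\infty}. \]

\subsection{A Dissipative Identity}

The next proposition will be used twice. Its first hypothesis holds by \eqref{rate}.

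\begin{proposition}\label{prop:in}
Let $(\beta,\alpha,c)$ be either $(\frac15,\frac3{25},\frac2{25})$ or $(\frac1{10},0,\frac18)$. Suppose that
\begin{equation}\label{hyp}
\int_T^{2T}|z|^2dt\lesssim T^{2\beta-1},\qquad T\ge1.
\end{equation}
Then
\begin{gather}
\frac{|n(t,s)|}{1-|n(t,s)|^2}\lesssim\jb{t}^{-c},\qquad s\in\Omega,\label{nsup}\\
|s|\int_0^T|n(t,s)|^2dt\lesssim T^\alpha\log T,\qquad s\in\del\Omega,\ |s|\le s_0,\ T\ge3.\label{nL2}
\end{gather}
\end{proposition}

\begin{proof}
Let $F(t,s):=\int_1^\infty\sinh^2\vartheta\,dx$. If $\re s>0$, then \eqref{herm} shows that $2(\re s)F=\log(|a|^2-|b|^2)$ at $x=1$. Hence \eqref{Laxt} gives
\begin{equation}\label{Ft}
F_t=\frac{(\im s)|n|^2-\im(z\bar n)}{1-|n|^2}.
\end{equation}
By \eqref{theta}, $\vartheta(x)\le\int_x^\infty|u|\le C(t)x^{-3/2}$. Thus \eqref{Ft} extends to $\re s=0$, and $F(0,s)\lesssim1$. For $s\in\Omega$, the first term in \eqref{Ft} is nonpositive.

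Set $Y=1+F$ and $\Gamma=\jb{t}^{-1/3}Y$. We claim that
\begin{equation}\label{trace}
\frac{|n|}{1-|n|^2}\lesssim\Gamma+\Gamma^{3/8}\qquad\text{at }x=1.
\end{equation}
It suffices to consider large $t$. The left side is $\sinh\vartheta_0\cosh\vartheta_0$, where $\vartheta_0=\vartheta(1)$. By \eqref{theta} and \eqref{point}, we have $\vartheta\ge\vartheta_0-Ct^{-1/2}h^{3/2}$ on $[1,1+h]$ for every $h\ge1$. Define $h$ by $Ct^{-1/2}h^{3/2}=\min\{\vartheta_0/2,1\}$. If $h<1$, then $\vartheta_0\lesssim t^{-1/2}$. If $h\ge1$, then $F\gtrsim t^{1/3}\vartheta_0^{8/3}$ when $\vartheta_0\le2$, and $F\gtrsim t^{1/3}e^{2\vartheta_0}$ when $\vartheta_0\ge2$. In each case \eqref{trace} follows.

For $s\in\Omega$, we deduce
\begin{equation}\label{Y}
Y_t+|\im s||n|^2\lesssim|z|\big(\jb{t}^{-1/3}Y+\jb{t}^{-1/8}Y^{3/8}\big).
\end{equation}
By \eqref{hyp}, $\int_T^{2T}|z|\lesssim T^\beta$. Note that $\beta<\frac13$, $\alpha=\frac85\max\{\beta-\frac18,0\}$ and $c=\frac18-\frac38\alpha$. Gronwall's inequality for $Y^{5/8}$ gives $Y\lesssim\jb{t}^\alpha$. Now \eqref{trace} gives \eqref{nsup}, and integration of \eqref{Y} gives
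\begin{equation}\label{diss}
|\im s|\int_0^T|n|^2dt\lesssim T^\alpha,\qquad s\in\Omega.
\end{equation}
This proves \eqref{nL2} for imaginary $s$.

Let $0<s\le s_0$ and $d=s/(4\log T)$. The function $s'\mapsto\log\int_0^T|n(t,s')|^2dt$ is subharmonic in the half-disc
\[ \{s':|s'-(s-id)|<s/2,\ \im s'>-d\}. \]
It is at most $\log(CT^\alpha/d)$ on the diameter by \eqref{diss}, and at most $\log T$ on the arc because $|n|<1$. The harmonic measure of the arc at the point $s$ is $O(1/\log T)$. The maximum principle gives \eqref{nL2} for real $s$.
\end{proof}

\subsection{High Frequencies}

\begin{lemma}\label{lem:high}
For $s\in\del\Omega$ with $|s|\ge s_0$, we have
\[ \sup_{t\ge0}|sn(t,s)-z(t)|\lesssim|s|^{-1/4},\qquad \int_0^\infty|sn(t,s)-z(t)|^2dt\lesssim|s|^{-1}. \]
\end{lemma}

\begin{proof}
{\bf Case 1: $s\ge s_0$.} By \eqref{Ricx}, $|n|\le2\|u\|_{L^\infty}/s$ for all $x$. Differentiating \eqref{Ricx}, we get $\del_x|n_x|\ge\frac s2|n_x|-2|u_x|$. Hence
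\[ |n_x(1)|\le2\int_1^\infty e^{-s(x-1)/2}|u_x|dx\lesssim s^{-1/2}\ell. \]
By \eqref{Ricx} again, $|sn-z|\lesssim s^{-1/2}\ell$, and $\ell\in L^2\cap L^\infty$.

{\bf Case 2: $s=i\xi$ with $\xi\le-s_0$.} In this case $\|\cdot\|$ denotes the norm of $L^2(1,\infty)$. Set
\[ w:=b_x=sb-ua,\qquad v:=sb-u=w+u(a-1). \]
Then $w_x=sw-(ua)_x$, and \eqref{Volt} gives
\begin{equation}\label{a-1}
\sup_{x\ge1}|a-1|\lesssim\|b\|\lesssim|\xi|^{-1}(1+\|v\|).
\end{equation}

We first show that $\|v(0)\|^2\lesssim|\xi|^{-1}$. At $t=0$, an integration by parts in \eqref{Volt} gives $|b|+|a-1|\lesssim|\xi|^{-1}$. Therefore
\[ w(x)=\int_x^\infty e^{-i\xi(y-x)}u_0'(y)dy+O(|\xi|^{-1}x^{-3/2}). \]
The integral is $O(x^{-3/2})$. It is also $O(|\xi|^{-3/4})$, as we see by integrating by parts in the region $y\le|\xi|^{1/2}$. These two bounds give the claim.

Next, $\|v\|^2=\xi^2F-2\re(s(a(1)-1))+\|u\|^2$. By \eqref{Ft}, \eqref{Laxt} and the local conservation of mass,
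\[ \frac d{dt}\|v\|^2=\im\big(\bar v(sw-N)\big)\big|_{x=1}
\le-\frac{|\xi|}2|w(1)|^2+\frac C{|\xi|}(|z|^2+|N|^2)(1+\|v\|^2), \]
where we used $v=w+u(a-1)$ and \eqref{a-1}. Lemma \ref{lem:Mor} and Gronwall's inequality yield
\[ \sup_t\|v\|^2+|\xi|\int_0^\infty|w(t,1)|^2dt\lesssim|\xi|^{-1}. \]
Consequently $|w(1)|^2\le2\|w\|\|(ua)_x\|\lesssim|\xi|^{-1/2}$. Since $sn-z=w(1)/a(1)$ and $|a|\ge1$, both estimates follow.
\end{proof}

We use \eqref{nsup} for $|s|\lesssim\jb{t}^{4c/5}$, and Lemma \ref{lem:high} with \eqref{point} for larger $s$. This gives, under \eqref{hyp},
\begin{equation}\label{sn}
\jb{s}|n(t,s)|\lesssim\jb{t}^{-c/5},\qquad s\in\del\Omega.
\end{equation}

\section{Proof of the local decay}

\subsection{Fourier Transform in Time}

The map $s\mapsto\omega=s^2/2$ sends $\Omega$ onto $\{\im\omega\le0\}$. We use it to regard functions on $\del\Omega$ as functions of $\omega\in\R$. We write $\hat f(\omega)=\int e^{-i\omega\tau}f(\tau)d\tau$.

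\begin{lemma}\label{lem:res}
For $\re s\ge0$, the problem
\[ -\tfrac12\varphi''+(V+\omega)\varphi=f\ \text{ in }(-1,1),\qquad \pm\varphi'(\pm1)+s\varphi(\pm1)=2g^\pm \]
has the unique solution
\[ \varphi(x)=\int_{-1}^1K(x,y)f(y)dy+K(x,1)g^++K(x,-1)g^-. \]
The kernel $K$ is analytic in $s$. The functions $(1+s)K$ and $\del_xK$, and their first derivatives in $s$, are bounded for $\re s\ge0$ and $x,y\in[-1,1]$.
\end{lemma}

\begin{proof}
Let $e_\pm$ be the solutions of the homogeneous equation which equal $e^{\mp sx}$ for $\pm x\ge\frac12$, and let $D=e_+e_-'-e_+'e_-$. They are entire in $s$, and $K=2e_+(\max\{x,y\})e_-(\min\{x,y\})/D$. By the Volterra equations for $e_\pm$, the functions $e^{\pm sx}e_\pm$, $\del_x(e^{\pm sx}e_\pm)$ and $D-2s$ are bounded together with their $s$-derivatives. So it suffices to show $D\ne0$. This holds for $\re s>0$ since $H\ge0$, and for imaginary $s\ne0$ since $|D|\ge2|s|$. At $s=0$, $e_+$ is convex and at least $1$, so $D=2\int e_+dV>0$.
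\end{proof}

Let $\chi$ be a smooth function which vanishes for $\tau\le0$, and let $t>0$. Let $\varphi(\omega,x)$ be the Fourier transform of $\chi1_{\tau<t}u(\tau,x)$. By \eqref{NLS} and \eqref{Rict}, $\varphi$ solves the problem in Lemma \ref{lem:res} with the data
\begin{equation}\label{data}
f+i\chi(t)e^{-i\omega t}u(t)\qquad\text{and}\qquad g^\pm+i\chi(t)e^{-i\omega t}n^\pm(t),
\end{equation}
where
\begin{equation}\label{fg}
\begin{split}
f&:=-\int_0^te^{-i\omega\tau}(i\chi'u+\chi\rho u)d\tau,\\
g^\pm&:=-\int_0^te^{-i\omega\tau}(i\chi'n^\pm+\chi G^\pm)d\tau.
\end{split}
\end{equation}

\subsection{A Borderline Estimate}

\begin{proposition}\label{prop:crit}
For $T\ge3$, $t\ge0$ and $s\in\del\Omega$,
\begin{gather}
\int_T^{2T}(|z^\pm|^2+|N^\pm|^2)dt\lesssim\frac{\log T}T,\label{crit}\\
\jb{s}|n^\pm(t,s)|\lesssim\jb{t}^{-1/40},\qquad 1-|n^\pm(t,s)|^2\gtrsim1.\label{small}
\end{gather}
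\end{proposition}

\begin{proof}
Suppose that \eqref{hyp} holds for both signs and for one of the two triples $(\beta,\alpha,c)$. We may assume that $T$ is large. Take $0\le\chi\in C_c^\infty(T/2,4T)$ with $\chi=1$ on $[T,2T]$ and $|\chi'|\lesssim1/T$, and take $t=4T$ in \eqref{data}. Let
\[ Z:=\sup_{0<|x|\le1}\big(\|\chi u(\cdot,x)\|_{L^2}+\|\chi u_x(\cdot,x)\|_{L^2}\big)<\infty. \]
By Lemma \ref{lem:res}, Plancherel's theorem and \eqref{point},
\[ Z\lesssim\int_{-1}^1\|f\|_{L^2_\omega}dx+\sum_\pm\|g^\pm\|_{L^2_\omega}\lesssim T^{-1}+\sum_\pm\|g^\pm\|_{L^2_\omega}. \]
To estimate $g$, we remove the leading terms for large $s$ by writing
\[ n=\frac z{1+s}+n_\circ,\qquad G=\frac{|z|^2z}{2(1+s)}+G_\circ. \]
The two leading terms contribute $O(T^{-1})$ to $\|g\|_{L^2_\omega}$, again by Plancherel's theorem. Since $|d\omega|=|s||ds|$, \eqref{nL2} and Lemma \ref{lem:high} give
\[ \int_0^{4T}\!\!\int_{|s|\le s_0}|n_\circ|^2d\omega d\tau\lesssim T^\alpha\log T,\qquad
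\int_0^\infty\!\!\int_{|s|\ge s_0}|n_\circ|^2d\omega d\tau\lesssim1. \]
Moreover,
\[ G_\circ=|z|^2n_\circ+\frac{(\bar N+\bar z)z^2}{2(1+s)^2}+\frac12(\bar N-s\bar z)\Big(n+\frac z{1+s}\Big)n_\circ. \]
On the support of $\chi$, we therefore have
\[ |G_\circ|\lesssim(|N|+|z|)\big(|n_\circ|+\jb{s}^{-2}|z|\big)\times
\begin{cases}T^{-c},&|s|\le s_0,\\T^{-c/5},&|s|\ge s_0,\end{cases} \]
by \eqref{nsup} and \eqref{sn}. The inequalities of Minkowski and Cauchy--Schwarz now give
\[ Z\lesssim T^{(\alpha-1)/2}\sqrt{\log T}+\big(T^{\alpha/2-c}\sqrt{\log T}+T^{-c/5}\big)Z. \]
For both triples, $\alpha/2<c$. Hence $Z^2\lesssim T^{\alpha-1}\log T$.

By \eqref{rate}, this argument applies with $\beta=\frac15$, and gives $Z^2\lesssim T^{-22/25}\log T$. Thus \eqref{hyp} holds with $\beta=\frac1{10}$. A second application gives \eqref{crit}. Finally, \eqref{small} follows from \eqref{sn} and \eqref{nsup} with $c=\frac18$.
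\end{proof}

\subsection{A Weighted Estimate}

Fix $\sigma\in(\frac12,1)$. For functions of $\omega$, we define
\[ \|g\|_{(\sigma)}:=\|\jb{\omega}^{-1/4}g\|_{H^\sigma},\qquad\|g\|_{(0)}:=\|\jb{\omega}^{-1/4}g\|_{L^2}. \]
We use the following facts.
\begin{enumerate}
\item[(i)] $\|\jb{\omega}^{\pm1/4}\hat h\|_{H^\sigma}\approx\|\jb{\tau}^\sigma h\|_{H^{\pm1/4}}$. Multiplication by the indicator function of an interval is bounded on $H^{\pm1/4}$, uniformly in the interval \cite{St}.
\item[(ii)] A bounded continuous function $m$ with $|m'(\omega)|\lesssim|\omega|^{-1/2}$ is a multiplier of $H^\sigma$, since it is the sum of an element of $H^\sigma$ and a bounded Lipschitz function. This applies to $\jb{\omega}^{1/2}K$, $\del_xK$ and $s\jb{\omega}^{-1/2}$.
\item[(iii)] For $t\ge1$, we have $\|e^{-i\omega t}g\|_{(\sigma)}\lesssim\|g\|_{(\sigma)}+t^\sigma\|g\|_{(0)}$. If $g$ is bounded and analytic in $\im\omega<0$, then the inverse Fourier transform of $e^{-i\omega t}g$ is supported in $[t,\infty)$, and the reverse inequality follows from (i).
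\item[(iv)] For $\sigma'\in\{0,\sigma\}$,
\[ \|\jb{\omega}^{1/2}g^2\|_{(\sigma')}\lesssim\|\jb{\omega}^{1/2}g\|_{L^\infty}\|g\|_{(\sigma')}. \]
This follows by expressing the $H^\sigma$ norm through differences of step at most one.
\end{enumerate}

Theorem \ref{thm:local} is contained in the following proposition.

\begin{proposition}\label{prop:weight}
Let $\chi$ be smooth, with $\chi=0$ for $\tau\le1$ and $\chi=1$ for $\tau\ge2$. Then
\[ \sup_{|x|\le1}\|\jb{\tau}^\sigma\chi u(\cdot,x)\|_{H^{1/4}(\R)}<\infty. \]
\end{proposition}

\begin{proof}
For $t\ge1$, set
\[ X(t):=\sum_\pm\big(\|n^\pm(t)\|_{(\sigma)}+t^\sigma\|n^\pm(t)\|_{(0)}\big). \]
It is locally bounded, because $|n|\lesssim\jb{s}^{-1}$ and $|\del_\omega n|\le C(t)|\omega|^{-1/2}$. For $t\ge2$, define $f$ and $g^\pm$ by \eqref{fg}, and set
\[ S(t):=\int_{-1}^1\|f\|_{(\sigma)}dx+\sum_\pm\|g^\pm\|_{(\sigma)}. \]
The first term is bounded, since $\jb{\tau}^\sigma\rho|u|\lesssim\ell$ for $|x|\le1$. By \eqref{G}, \eqref{small} and (ii)--(iv),
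\begin{equation}\label{S}
S(t)\lesssim1+\int_2^tk(\tau)X(\tau)d\tau,\qquad k:=\tau^{-1/40}\sum_\pm(|z^\pm|+|N^\pm|).
\end{equation}
The function $k$ is integrable on $(2,\infty)$ by \eqref{crit}.

According to \eqref{data}, write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ corresponds to the data $(f,g^\pm)$. By Lemma \ref{lem:res} and (ii),
\[ \|\jb{\omega}^{1/2}\varphi_1\|_{(\sigma)}+\|\del_x\varphi_1\|_{(\sigma)}\lesssim S(t), \]
uniformly in $|x|\le1$. The functions $e^{i\omega t}\varphi_2$ and $e^{i\omega t}\del_x\varphi_2$ are bounded and analytic in $\im\omega<0$. Hence the inverse Fourier transforms of $\varphi_2$ and $\del_x\varphi_2$ are supported in $[t,\infty)$. It follows that $\chi1_{\tau<t}u$ equals $1_{\tau<t}$ times the inverse Fourier transform of $\varphi_1$, and similarly for $u_x$. By (i),
\begin{equation}\label{sig}
\|\jb{\tau}^\sigma\chi1_{\tau<t}u(\cdot,x)\|_{H^{1/4}}+\|\jb{\tau}^\sigma\chi1_{\tau<t}u_x(\cdot,x)\|_{H^{-1/4}}\lesssim S(t).
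\end{equation}
The boundary conditions for $\varphi$ read
\[ 2ie^{-i\omega t}n^\pm(t)=\pm\del_x\varphi(\pm1)+s\varphi(\pm1)-2g^\pm. \]
Thus \eqref{sig} and (i)--(iii) give $X(t)\lesssim S(t)$. By \eqref{S} and Gronwall's inequality, $X$ and $S$ are bounded. We conclude by letting $t\to\infty$ in \eqref{sig}.
\end{proof}

In particular, for $T\ge2$, an interval $J\subset[T,2T]$ and $|x|\le1$,
\begin{equation}\label{dyadic}
\begin{gathered}
\|u(\cdot,x)\|_{L^p(J)}\lesssim T^{1/p-1/2-\sigma}\quad(1\le p\le2),\\
\|1_J\tau u(\cdot,x)\|_{H^{1/4}}\lesssim T^{1-\sigma}.
\end{gathered}
\end{equation}

\section{Proof of the modified scattering}

\subsection{Scattering Data}

From now on, $\xi\in\R$ and $s=i\xi$. We write $\psi=(a_+,b_+)^T$ for the Jost solution \eqref{Volt}. We denote by $(a_-,b_-)$ the Jost solution of the reflected potential with the parameter $-i\xi$, evaluated at $-x$. Then $\psi_-:=(a_-,-b_-)^T$ solves $\del_x\psi_-=\cX\psi_-$, and it solves \eqref{Laxt} for $x\le-1$. The scattering data
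\begin{equation}\label{AB}
A:=a_+\overline{a_-}+b_+\overline{b_-},\qquad B:=e^{-i\xi x}(a_-b_++a_+b_-)
\end{equation}
do not depend on $x$. They satisfy $|A|^2-|B|^2=1$ and
\begin{equation}\label{aout}
a_+=Aa_--e^{i\xi x}B\overline{b_-},\qquad a_-=\bar Aa_+-e^{i\xi x}B\overline{b_+}.
\end{equation}

We recall the following facts, which hold for every potential $u\in H^1$ with $xu\in L^2$ (see \cite{FT,DZ03}). The functions $a_\pm-1$ and $b_\pm$ belong to $H^1(\R_\xi)$. Each of the functions $h=a_+,a_-,A$ extends analytically to a half-plane, has modulus at least one, and satisfies
\begin{equation}\label{outer}
\log h=2\Pi\log|h|,
\end{equation}
where $\Pi$ is the orthogonal projection of $L^2(\R)$ onto the Hardy space of that half-plane. The trace formulas are
\begin{equation}\label{tr}
\int\log|A|^2\frac{d\xi}{2\pi}=\int|u|^2dx,\qquad\int\xi^2\log|A|^2\frac{d\xi}{2\pi}=\int(|u_x|^2+|u|^4)dx.
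\end{equation}

We set
\[ \mathcal B(t,\xi):=e^{it\xi^2/2}B(t,\xi),\qquad\Phi:=a_+a_-,\qquad\Psi:=b_+b_-. \]

\begin{lemma}
We have
\begin{equation}\label{Bt}
i\del_t\mathcal B=e^{it\xi^2/2}\int e^{-i\xi x}(u\Phi-\bar u\Psi)\,dV(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $Q=i\psi_t-\cT\psi$. It vanishes at $x=1$, and by \eqref{curv},
\[ \del_x\big(e^{-sx}\det(\psi_-,Q)\big)=-e^{-sx}(u\Phi-\bar u\Psi)V. \]
Differentiating $B=e^{-sx}\det(\psi_-,\psi)$ in $t$ at $x=-1$, we get $iB_t=\frac{\xi^2}2B+e^s\det(\psi_-,Q)$. These two identities give \eqref{Bt}.
\end{proof}

In the next lemma, all norms are taken in $\xi\in\R$.

\begin{lemma}\label{lem:Phi}
Uniformly for $t\ge0$ and $|x|\le1$, we have
\begin{gather}
|A|+|a_\pm|+|b_\pm|\lesssim1,\label{bdd}\\
\|\Phi-1\|_{L^2}+\|\xi(\Phi-1)-\mu\|_{L^2}\lesssim1,\qquad\|\jb{\xi}\Psi\|_{L^2}\lesssim\jb{t}^{-1/40},\label{exp}\\
\|\del_\xi\Phi\|_{L^2}+\|\del_\xi\Psi\|_{L^2}\lesssim\jb{t},\label{der}
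\end{gather}
where $\mu=\mu(t,x)$ is bounded and independent of $\xi$. Moreover, for $t\ge T\ge1$,
\begin{equation}\label{slow}
\|\Phi(t)-\Phi(T)\|_{L^2}\lesssim T^{-1/40}+\|\mathcal B(t)-\mathcal B(T)\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} Let the pair of indices (in, out) stand for $(+,-)$ if $\xi\le0$, and for $(-,+)$ if $\xi>0$. We claim that
\begin{equation}\label{bin}
|b_{\rm in}|\lesssim\jb{t}^{-1/40}\jb{\xi}^{-1},\qquad|x|\le1.
\end{equation}
By symmetry, let $\xi\le0$. At $x=1$, this is \eqref{small}. Then $\psi$ is bounded on $[-1,1]$ by Gronwall's inequality, and $\|ua_+\|_{W^{1,1}(-1,1)}\lesssim\jb{t}^{-1/2}$ by \eqref{point}. The claim follows from
\[ b_+(x)=e^{i\xi(x-1)}b_+(1)+\int_x^1e^{i\xi(x-y)}ua_+dy. \]
By \eqref{aout}, $|a_{\rm out}/A|$ lies between $|a_{\rm in}|-|b_{\rm in}|$ and $|a_{\rm in}|+|b_{\rm in}|$. Since $|a_{\rm in}|^2=1+|b_{\rm in}|^2$, we get
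\begin{equation}\label{logs}
0\le\log|a_{\rm in}|\le|b_{\rm in}|,\qquad\big|\log|a_{\rm out}|-\log|A|\big|\le|b_{\rm in}|.
\end{equation}
Hence $|\del_t\mathcal B|\lesssim(1+|\mathcal B|)\int|u|dV$. The last integral is integrable in time by \eqref{dyadic}, and \eqref{bdd} follows. Since $|A|^2=1+|\mathcal B|^2$, we obtain \eqref{slow} from \eqref{outer}, \eqref{logs} and \eqref{bin}.

{\bf Step 2.} Fix $x$. Let $\tilde u(y)=u(y)$ for $y\ge x$ and $\tilde u(y)=u(x)\max\{1+y-x,0\}$ for $y\le x$. This potential is bounded in $H^1$, and has the same $a_+$, $b_+$ at $x$ as $u$. Integrating by parts in \eqref{Volt}, we see that its other Jost solution satisfies, at $x$,
\[ \tilde a_-=1+O(\jb{\xi}^{-1}),\qquad-i\xi\tilde b_-=u(x)+O(\jb{\xi}^{-1}). \]
Its scattering data are bounded by \eqref{bdd}, so \eqref{tr} gives $\|\jb{\xi}\tilde B\|_{L^2}\lesssim1$. By \eqref{AB},
\begin{equation}\label{b+}
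b_+=(e^{i\xi x}\tilde B-a_+\tilde b_-)/\tilde a_-.
\end{equation}
Thus $|b_+|\lesssim|\tilde B|+\jb{\xi}^{-1}$, and $\jb{\xi}\log|a_+|$ is bounded in $L^2$. The commutator of $\Pi$ with $\xi$ sends a function to a constant multiple of its integral. So \eqref{outer} gives a bounded $\mu_+$ such that
\[ \|\log a_+\|_{L^2}+\|\xi\log a_+-\mu_+\|_{L^2}\lesssim1. \]
Returning to \eqref{b+}, we also get
\begin{equation}\label{sb}
\|a_+-1\|_{L^2}+\|b_+\|_{L^2}+\|i\xi b_+-u(x)\|_{L^2}\lesssim1.
\end{equation}
The analogous bounds hold for $a_-$ and $b_-$. The real part of $h=\log a_++\log a_-$ is bounded, so $|\Phi-1-h|\lesssim\min\{|h|,|h|^2\}$. This proves the first estimate in \eqref{exp} with $\mu=\mu_++\mu_-$. The second follows from \eqref{bin} and \eqref{sb}.

{\bf Step 3.} Let $P=\det(\psi,\del_s\psi)=a_+^2\del_sn$. At $x=1$, \eqref{Laxt} and \eqref{sb} give
\[ iP_t-\frac{\xi^2}2P=\frac12za_+^2-\frac12\bar zb_+^2-sa_+b_+=-\frac z2+O_{L^2}(1). \]
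The change of variables $\omega=-\xi^2/2$ and the Sobolev inequality show that
\begin{equation}\label{Pl}
\begin{gathered}
\Big\|\int e^{i\tau\xi^2/2}h(\tau)d\tau\Big\|_{L^2_\xi}\lesssim\|h\|_{L^{4/3}},\\
\Big\|\xi\int e^{i\tau\xi^2/2}h(\tau)d\tau\Big\|_{L^2_\xi}\lesssim\|h\|_{H^{1/4}}.
\end{gathered}
\end{equation}
Hence $\|P(t,1)\|_{L^2}\lesssim\jb{t}$. Since $P_x=sP+a_+b_+$, the same bound holds for $|x|\le1$. It therefore holds for $\del_\xi n$, then for $\del_\xi\log|a_+|=-\frac12\del_\xi\log(1-|n|^2)$, and then, by \eqref{outer}, for $\del_\xi a_+$ and $\del_\xi b_+$. By reflection, we obtain \eqref{der}.
\end{proof}

\subsection{Convergence of the Scattering Data}

We fix $\sigma=0.999$ and $\theta=0.51$. What matters is that $\theta>\frac12$.

\begin{proposition}\label{prop:conv}
There exists $\mathcal B_\infty\in H^\theta(\R)$ such that, for $t\ge2$,
\[ \|\mathcal B(t)-\mathcal B_\infty\|_{H^\theta}\lesssim t^{-1/1000}. \]
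\end{proposition}

\begin{proof}
Let $2\le T\le T'\le2T$ and $\Delta=\mathcal B(T')-\mathcal B(T)$. By \eqref{Bt},
\[ \Delta=-i\int e^{-i\xi x}\int_T^{T'}e^{i\tau\xi^2/2}(u\Phi-\bar u\Psi)\,d\tau\,dV(x). \]
We estimate the inner integral uniformly in $x$, using \eqref{dyadic}, \eqref{Pl} and Lemma \ref{lem:Phi}.

First, writing $\Phi=1+O_{L^2}(1)$, we get $\|\Delta\|_{L^2}\lesssim T^{1/2-\sigma}$. By \eqref{slow}, it follows that $\|\Phi(\tau)-\Phi(T)\|_{L^2}\lesssim T^{-1/40}$ for $\tau\in[T,2T]$. Now we write $\Phi(\tau)=\Phi(T)+O_{L^2}(T^{-1/40})$ instead. As $\Phi(T)$ is bounded, we obtain the better estimate
\[ \|\Delta\|_{L^2}\lesssim T^{1/4-\sigma}+T^{1/2-\sigma-1/40}\lesssim T^{1/2-\sigma-1/40}. \]

Next, we differentiate in $\xi$. The derivative of the phase produces
\[ i\tau\xi(u\Phi-\bar u\Psi)=i\tau\xi u+i\tau\mu u+O_{L^2}(T|u|). \]
We apply \eqref{Pl} to the first two terms. By \eqref{der}, the derivatives of $\Phi$ and $\Psi$ also contribute $O_{L^2}(T|u|)$. Thus
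\[ \|\Delta\|_{H^1}\lesssim T^{1-\sigma}+T^{5/4-\sigma}+T^{3/2-\sigma}\lesssim T^{3/2-\sigma}. \]
By interpolation,
\[ \|\Delta\|_{H^\theta}\lesssim T^{1/2-\sigma+\theta-(1-\theta)/40}\le T^{-1/1000}. \]
Since $\mathcal B(2)\in H^1$, summation over dyadic intervals completes the proof.
\end{proof}

\subsection{Asymptotics of the Solution}

For $r\in H^\theta(\R)$ with $\|r\|_{L^\infty}<1$, we define
\begin{gather*}
\nu_r:=-\frac1{2\pi}\log(1-|r|^2),\qquad
\phi_r(y):=\int_y^\infty\frac{\nu_r(\xi)-\nu_r(y)1_{\xi<y+1}}{\xi-y}d\xi,\\
W_r(y):=e^{-2i\phi_r(y)}\mathfrak b(r(y)).
\end{gather*}
Here $\mathfrak b$ is the smooth function on the unit disc given by the parabolic cylinder problem, see Appendix A. It satisfies $|\mathfrak b(w)|^2=-\frac1{2\pi}\log(1-|w|^2)$, so $|W_r|^2=\nu_r$. Since $H^\theta\subset C^{\theta-1/2}$, the function $W_r$ is bounded and continuous, and $r\mapsto W_r$ is locally Lipschitz from $H^\theta$ to $L^\infty$.

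The following version of the Deift--Zhou formula is a statement about a single potential, and involves no evolution equation. It is proved in Appendix A.

\begin{proposition}\label{prop:DZ}
Let $v\in H^1$ with $xv\in L^2$ have the scattering data $A,B$. Suppose that $r:=e^{it\xi^2/2}B/\bar A$ satisfies $\|r\|_{H^\theta}\le C_0$ and $\|r\|_{L^\infty}\le1-1/C_0$. If $t\ge t_0(C_0)$, then for all $y\in\R$,
\[ \big|v(ty)-t^{-1/2}e^{ity^2/2-i\nu_r(y)\log t}W_r(y)\big|\le C(C_0)\,t^{-1/4-\theta/2}. \]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r(t)=\mathcal B(t)/\overline{A(t)}$. By \eqref{outer}, $A=\exp\Pi\log(1+|\mathcal B|^2)$. Since $H^\theta$ is an algebra on which $\Pi$ is bounded, Proposition \ref{prop:conv} gives $r_\infty$ with
\[ \|r(t)-r_\infty\|_{H^\theta}\lesssim t^{-1/1000}. \]
Also $|r|^2=1-|A|^{-2}$ stays away from $1$ by \eqref{bdd}. We apply Proposition \ref{prop:DZ} to $v=u(t)$. Replacing $r(t)$ by $r_\infty$ in the main term costs $O(t^{-1/2-1/1000}\log t)$. This proves \eqref{asym} in $L^\infty$ with $W=W_{r_\infty}$ and $\kappa=1/2000$, and hence the decay estimate.

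Passing to the limit in \eqref{tr}, we get $\|W\|_{L^2}=\|u_0\|_{L^2}$. The functions
\[ y\mapsto t^{1/2}e^{-ity^2/2+i|W(y)|^2\log t}u(t,ty) \]
converge uniformly to $W$ and have the same $L^2$ norm as $W$. So they converge in $L^2$, which means that $\|R(t)\|_{L^2}\to0$. Finally, $t^{1/2}|u(t,0)|\to|W(0)|$ and $u(\cdot,0)\in L^2(0,\infty)$, so $W(0)=0$.
\end{proof}

\appendix

\section{Steepest descent for reflection coefficients of low regularity}

We prove Proposition \ref{prop:DZ}, following \cite{DMM,CPe}. Constants depend only on $C_0$. Let $x=ty$, $\Theta(k)=kx-tk^2/2$, $\nu=\nu_r(y)$ and $\sigma_3={\rm diag}(1,-1)$.

{\bf Step 1: The Riemann--Hilbert problem.} We extend $\xi$ to a complex variable $k$. For a vector function $f$, let $f^\sharp(k)=(\overline{f_2(\bar k)},\overline{f_1(\bar k)})^T$. Set
\[ M(k):=\begin{cases}\big(\psi_-(k)/\overline{A(\bar k)},\ \psi^\sharp(k)\big),&\im k>0,\\
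\big(\psi(k),\ \psi_-^\sharp(k)/A(k)\big),&\im k<0.\end{cases} \]
This matrix is bounded, analytic off $\R$, and tends to $I$ at infinity. By \eqref{Volt}, $v(x)=\lim ikM_{21}(k)$ as $k\to y-i\infty$. The identity $\psi=A\psi_-+Be^{ikx}\psi_-^\sharp$ on $\R$ shows that the boundary values from above and below satisfy
\[ M_+=M_-\begin{pmatrix}1-|r|^2&\bar re^{-i\Theta}\\-re^{i\Theta}&1\end{pmatrix}. \]

Let $\delta(k)=\exp\big(i\int_y^\infty\nu_r(\xi)(\xi-k)^{-1}d\xi\big)$ and $\delta_*(k)=e^{i\phi_r(y)}(y-k)^{-i\nu}$. These functions and their inverses are bounded. Since $\nu_r\in C^{\theta-1/2}\cap L^2$, the Plemelj--Privalov theorem gives
\begin{equation}\label{delta}
|\delta^{\pm2}(k)-\delta_*^{\pm2}(k)|\lesssim|k-y|^{\theta-1/2}.
\end{equation}
With $r_1=r/(1-|r|^2)$, the jump matrix of $M\delta^{-\sigma_3}$ is
\begin{equation}\label{fact}
\begin{aligned}
&\begin{pmatrix}1&\bar r\delta^2e^{-i\Theta}\\0&1\end{pmatrix}
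\begin{pmatrix}1&0\\-r\delta^{-2}e^{i\Theta}&1\end{pmatrix}&&\text{for }k<y,\\
&\begin{pmatrix}1&0\\-r_1\delta_-^{-2}e^{i\Theta}&1\end{pmatrix}
\begin{pmatrix}1&\bar r_1\delta_+^2e^{-i\Theta}\\0&1\end{pmatrix}&&\text{for }k>y.
\end{aligned}
\end{equation}

{\bf Step 2: Extension of the factors.} Write $k-y=\lambda+i\eta$, and consider the four sectors $0<|\eta|<|\lambda|$. We extend each right factor in \eqref{fact} to the adjacent upper sector, and each left factor to the adjacent lower sector. In each case, the exponential has modulus $e^{-t|\lambda\eta|}$.

Let $h\delta^{\pm2}$ be one of the four coefficients, with $h\in\{r,\bar r,r_1,\bar r_1\}$. Let $\tilde h(k)$ be the mollification of $h$ at scale $|\eta|$, evaluated at $\re k$. Then
\[ |\tilde h(k)-h(y)|\lesssim|k-y|^{\theta-1/2},\qquad\|\bar\del\tilde h\|_{L^2_\lambda}\lesssim|\eta|^{\theta-1}. \]
We extend the coefficient by
\[ q:=\chi\tilde h\delta^{\pm2}+(1-\chi)h(y)\delta_*^{\pm2}, \]
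where $\chi$ is a smooth function of $\arg(k-y)$, equal to $1$ on $\R$ and to $0$ on the diagonal ray. By \eqref{delta}, $|\bar\del q|\lesssim|\bar\del\tilde h|+|k-y|^{\theta-3/2}$. Hence
\begin{equation}\label{dbar}
\|\bar\del q\|_{L^2_\lambda}\lesssim|\eta|^{\theta-1}.
\end{equation}
We multiply $M\delta^{-\sigma_3}$ on the right by the inverse of the extended factor in the upper sectors, and by the extended factor in the lower sectors. The resulting matrix $\tilde M$ has no jump on $\R$.

{\bf Step 3: The model problem.} Let $\zeta=\sqrt t(k-y)$, and choose $d$ with $d^2=e^{ity^2/2-i\nu\log t-2i\phi_r(y)}$. Then
\[ \delta_*^{-2}e^{i\Theta}=d^2(-\zeta)^{2i\nu}e^{-i\zeta^2/2}. \]
So the jumps of $d^{\sigma_3}\tilde Md^{-\sigma_3}$ on the four rays depend only on $\zeta$ and $w=r(y)$. Up to a reflection and complex conjugation, they are those of the parabolic cylinder problem. We use the following properties of its explicit solution $P_w$ (see \cite{DIZ,DMM}). It is analytic off the rays, it has determinant one, and it is bounded uniformly for $|w|\le1-1/C_0$. Moreover, $P_w=I+P^{(1)}_w/\zeta+O(\zeta^{-2})$, where $\mathfrak b(w):=i(P_w^{(1)})_{21}$ is smooth in $|w|<1$ and $|\mathfrak b(w)|^2=-\frac1{2\pi}\log(1-|w|^2)$.

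{\bf Step 4: The error.} The matrix $U:=\tilde M\,(d^{-\sigma_3}P_wd^{\sigma_3})^{-1}$ is bounded and has no jumps. It satisfies $\bar\del U=U\Xi$, where $\Xi$ is supported in the four sectors and $|\Xi|\lesssim|\bar\del q|e^{-t|\lambda\eta|}$. By \eqref{dbar} and the Cauchy--Schwarz inequality in $\lambda$,
\begin{align*}
\iint\frac{|\Xi(k)|}{|k-k'|}d\lambda d\eta&\lesssim\int|\eta|^{\theta-1}|\eta-\im k'|^{-1/2}e^{-t\eta^2}d\eta\lesssim t^{1/4-\theta/2},\\
\iint|\Xi|\,d\lambda d\eta&\lesssim\int|\eta|^{\theta-1}(t|\eta|)^{-1/2}e^{-t\eta^2/2}d\eta\lesssim t^{-1/4-\theta/2},
\end{align*}
uniformly in $k'$. Since $U\to I$ as $k\to y-i\infty$, Liouville's theorem gives
\[ U(k')=I-\frac1\pi\iint\frac{U(k)\Xi(k)}{k-k'}d\lambda d\eta. \]
The first estimate shows that $\|U\|_{L^\infty}\le2$ for $t\ge t_0$. The second, with dominated convergence, shows that $U=I+U^{(1)}/k+o(1/k)$ as $k\to y-i\infty$, where $|U^{(1)}|\lesssim t^{-1/4-\theta/2}$. On this vertical line, $M=Ud^{-\sigma_3}P_wd^{\sigma_3}\delta^{\sigma_3}$ and $\delta\to1$. Therefore
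\[ v(x)=t^{-1/2}d^2\,\mathfrak b(r(y))+iU^{(1)}_{21}, \]
which proves Proposition \ref{prop:DZ}.\qed

\end{document}
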